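\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\begin{document}
\title[Subdiffusivity of the critical Lorentz gas]{Subdiffusivity of the 2D Lorentz gas at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a point particle reflected elastically by overlapping unit discs whose centres form a Poisson process in the plane, at the density where the vacant set ceases to percolate. We prove that its mean square displacement is $O(t^{1-\epsilon})$, confirming the subdiffusive behaviour predicted in the physics literature since the 1980s. We also show that on the incipient infinite vacant cluster, the time needed to reach distance $n$ is almost surely at least $n^{2+\epsilon}$ for large $n$. This is a counterpart, for a deterministic flow, of H. Kesten's theorem on random walk. The proofs combine the invariance of Liouville measure with a new estimate in critical continuum percolation: an annulus of size $n$ can be sealed by closing gaps whose expected total width is smaller, by a power of $n$, than the one-arm probability.
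\end{abstract}

\maketitle

\section{Introduction}

W. G\"otze, E. Leutheusser and S. Yip predicted \cite{GLY} that a particle moving among randomly placed, overlapping hard scatterers (the random \emph{Lorentz gas}) stops diffusing at a critical density. J. Machta and S. Moore \cite{MM} analyzed this transition through the percolation of the space left free by the scatterers. Simulations \cite{HFF,BHMFF} indicate that exactly at the percolation threshold, the position $X(t)$ of the particle satisfies
\begin{equation}\label{eq:prediction}
\EE|X(t)|^2\approx t^{2/z}\quad\text{with } z>2,
\end{equation}
where $z\approx 3.04$ in two dimensions. In this paper we prove that the planar motion is indeed subdiffusive by a power of $t$.

The scatterers are unit discs centred at the points of a Poisson process of critical intensity $\lambda_c$, and $\cV$ is the complement of their union. The particle starts at the origin with unit speed and a uniformly distributed direction. (Full definitions are in the next section.) Our bounds involve the vacant one-arm probability
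\[
\theta(n)=\PP(\mathbf 0\text{ is connected in }\cV\text{ to the circle of radius }n).
\]
It is known that for some $\alpha\in(0,1)$,
\begin{equation}\label{eq:onearm}
\theta(n)\le Cn^{-\alpha},\qquad n\ge1.
\end{equation}

\begin{theorem}\label{thm:msd}
There exist $\kappa>0$ and $C<\infty$ such that the planar Lorentz gas at intensity $\lambda_c$ satisfies
\[
\EE\Big[\sup_{s\le t}|X(s)|^2\ \Big|\ \mathbf 0\in\cV\Big]\le C\,t^{\frac{2-\alpha}{2+\kappa}},\qquad t\ge1,
\]
where $\alpha$ is the exponent in \eqref{eq:onearm}.
\end{theorem}

\begin{Remark}
If the exponent in \eqref{eq:prediction} exists, then $z\ge 2(2+\kappa)/(2-\alpha)>2$. Confinement to the bounded components of $\cV$, that is, \eqref{eq:onearm} alone, gives only the bound $Ct^{2-\alpha}$. Our $\kappa$ comes from crossing estimates and is not expected to be sharp. We prove no lower bound on the displacement, and we do not treat dimension three.
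\end{Remark}

\begin{Remark}
At intensity $\lambda_c-\delta$, where $\cV$ percolates, the same bound holds for $1\le t\le1/\delta$. Indeed, adding independent scatterers of intensity $\delta$ leaves a given trajectory of length $t$ untouched with probability at least $e^{-\delta(2t+\pi)}$.
\end{Remark}

The average in Theorem~\ref{thm:msd} includes particles which start in small components of $\cV$. Our second theorem shows that the motion remains subdiffusive when these are excluded. Let
\[
\tau(n)=\inf\{t\ge0:|X(t)-X(0)|\ge n\},
\]
and let $\PP_N$ be $\PP$ conditioned on the event defining $\theta(N)$. Limit points of $\PP_N$ as $N\to\infty$ describe the \emph{incipient infinite void}; see Section~\ref{sec:iic}.

\begin{theorem}[Quenched subdiffusivity]\label{thm:quenched}
Let $\kappa$ be as in Theorem~\ref{thm:msd}. There is a constant $C$ such that for all $N\ge n\ge5$ and $t>0$,
\begin{equation}\label{eq:conditioned}
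\PP_N(\tau(n)\le t)\le C\,t\,n^{-2-\kappa}.
\end{equation}
Moreover, let $\PP_\infty$ be any incipient infinite void measure and let $\epsilon<\kappa$. For $\PP_\infty$-almost every configuration and almost every initial direction,
\[
\tau(n)\ge n^{2+\epsilon}\quad\text{for all sufficiently large }n.
\]
\end{theorem}

\begin{Remark}\label{rem:general}
We do not use the hyperbolicity or the ergodicity of the billiard. Theorem~\ref{thm:msd} therefore extends to other motions in equilibrium, such as that of a charge in a magnetic field or of a tagged particle in a gas. This is explained in the Appendix.
\end{Remark}

The closest earlier results concern simple random walk. H. Kesten \cite{K1} proved that it is subdiffusive on the incipient infinite cluster \cite{K2} of planar bond percolation. M. Damron, J. Hanson and P. Sosoe \cite{DHS} gave an almost sure version in terms of exit times, and S. Ganguly and J. R. Lee \cite{GL} a version in the intrinsic metric. These proofs start from diffusive bounds that hold for reversible Markov chains in general. No such bound holds for billiards in general.

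For the Lorentz gas itself, L. Bunimovich and Ya. Sinai \cite{BS} proved convergence to Brownian motion for periodic scatterers with finite horizon. Work on Poisson scatterers has centred on the limit of low density. We mention the results of G. Gallavotti \cite{G}, H. Spohn \cite{S}, C. Boldrighini, L. Bunimovich and Ya. Sinai \cite{BBS}, and C. Lutsko and B. T\'oth \cite{LT}. To our knowledge, not even a diffusive upper bound has appeared at the critical density.

Section~\ref{sec:model} defines the model and collects the facts that we take from the literature. In Section~\ref{sec:proofs} we deduce both theorems from a single percolation estimate, \eqref{eq:barrier}. That estimate is derived in Section~\ref{sec:barrier}.

\subsection{Notation}
We write $B(x,r)$ for the closed disc with centre $x$ and radius $r$, and set
\[
B(r)=B(\mathbf 0,r),\qquad A(r,R)=\{x:r\le|x|\le R\},\qquad S(n)=[-n,n]^2.
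\]
A \emph{crossing} of an annulus is a path in it which joins its two boundary circles. The second coordinate of $x\in\mathbb R^2$ is its \emph{height} $h(x)$, and $|U|$ is the area of a set $U$.

The letters $c$ and $C$ denote positive deterministic constants, which may change from line to line. We write $f\lesssim g$ for $f\le Cg$.

\section{The Lorentz gas}\label{sec:model}

\subsection{Definition of the model}
Let $\omega$ be a Poisson process of intensity $\lambda$ in $\mathbb R^2$. The occupied and vacant sets are
\[
\cO=\bigcup_{a\in\omega}B(a,1),\qquad \cV=\mathbb R^2\setminus\cO.
\]
A path is \emph{occupied} or \emph{vacant} if it lies in the corresponding set. The components of $\cV$ are called \emph{voids}. Almost surely, no two of the circles $\partial B(a,1)$ are tangent and no three have a common point. Thus $\partial\cO$ is a disjoint union of simple curves made of circular arcs, each with $\cO$ on one side and $\cV$ on the other.

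The sets $\cO$ and $\cV$ have the same percolation threshold $\lambda_c\in(0,\infty)$ \cite{R,A,ATT}. From now on $\lambda=\lambda_c$. By \eqref{eq:onearm}, all voids are almost surely bounded.

The particle moves in straight lines at unit speed and is reflected specularly at $\partial\cO$. Let $m_\omega$ be the \emph{Liouville measure} on $\cV\times\mathbb S^1$, the product of area and the uniform probability on directions. Each void is a bounded billiard table with piecewise smooth boundary. Hence the flow is defined for all times from $m_\omega$-almost every initial condition, and it preserves $m_\omega$ \cite[Chapter~6]{CFS}.

We denote by $\PP$ the joint law of $\omega$ and an independent uniform direction. By translation invariance and Fubini's theorem, the trajectory started at $\mathbf 0$ is $\PP$-almost surely well defined on $\{\mathbf 0\in\cV\}$. If $\mathbf 0\notin\cV$, we set $\tau(n)=\infty$.

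\subsection{Crossing probabilities}
We use the Harris--FKG inequality for Poisson processes \cite[Theorem~20.4]{LP}, and the independence of the restrictions of $\cO$ to sets at distance greater than $2$. We also use the Russo--Seymour--Welsh (RSW) theory of R. Roy \cite{R} and K. Alexander \cite{A}, in the form given by D. Ahlberg, V. Tassion and A. Teixeira \cite[Theorem~1.1]{ATT}: for every $k>0$ there is $c(k)>0$ such that, for all $r\ge1$,
\begin{equation}\label{eq:rsw}
c(k)\le\PP\big([0,kr]\times[0,r]\text{ has an occupied left-right crossing}\big)\le1-c(k).
\end{equation}
By planar duality, the same holds for vacant crossings.

The usual gluing constructions give the following consequences. An annulus $A(r,2r)$, $r\ge1$, contains an occupied circuit around the origin with probability at least $c$, and likewise a vacant one. This implies \eqref{eq:onearm}. Next, fix a smooth arc $\sigma$ and $\epsilon>0$. For large $r$, with probability at least $c(\sigma,\epsilon)$, there is an occupied path within distance $\epsilon r$ of $r\sigma$ which joins the $\epsilon r$-neighbourhoods of its endpoints. The same is true for vacant paths. Finally,
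\begin{equation}\label{eq:quasi}
\theta(r)\lesssim\theta(2r),\qquad \theta(r)\,\theta(r,R)\lesssim\theta(R),\qquad 1\le r\le R,
\end{equation}
where $\theta(r,R)$ is the probability of a vacant crossing of $A(r,R)$.

\subsection{The incipient infinite void}\label{sec:iic}
Let $\mathcal F_n$ be generated by $\omega\cap B(n+1)$ and the initial direction. We compare $\PP_N$ with $\PP$ by the decoupling argument used for bond percolation in \cite{K2} and \cite[Appendix]{DHS}. For $N\ge n\ge5$,
\begin{equation}\label{eq:domination}
\PP_N(E)\lesssim\frac{\PP(E)}{\theta(n)},\qquad E\in\mathcal F_n.
\end{equation}
If $N\le2n$, this holds because $\theta(n)\lesssim\theta(N)$. If $N>2n$, then $E$ is independent of the crossings of $A(2n,N)$. Thus $\PP_N(E)\le\PP(E)\theta(2n,N)/\theta(N)$, and \eqref{eq:quasi} applies.

By \eqref{eq:domination}, the densities of $\PP_N$ with respect to $\PP$ on $\mathcal F_n$ are bounded uniformly in $N$. Weak compactness and a diagonal argument give sequences $N_k\to\infty$ along which $\PP_{N_k}(E)$ converges for every $E\in\bigcup_n\mathcal F_n$. The limit extends to a probability measure $\PP_\infty$, under which the void containing $\mathbf 0$ is unbounded. We call any such limit an \emph{incipient infinite void measure}. Its uniqueness will not be needed. It satisfies \eqref{eq:domination}, so the trajectory is $\PP_\infty$-almost surely well defined.

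\section{Proofs of Theorems~\ref{thm:msd} and~\ref{thm:quenched}}\label{sec:proofs}

The idea is as follows. The voids which escape from a box of size $n$ occupy an area of order $n^2\theta(n)$ in it. Since the flow preserves volume, a gap of width $w$ lets through a volume of at most $w$ per unit time. If all exits can be blocked by closing gaps of total width $W$, then a typical particle in these voids needs time at least $n^2\theta(n)/W$ to leave. Estimates of escape times by this ratio of area to width are familiar from the work of J. Machta and R. Zwanzig \cite{MZ}, and the role of narrow gaps near the threshold was emphasized in \cite{MM}. To beat the diffusive time $n^2$, we need $W$ to be much smaller than $\theta(n)$.

\subsection{Barriers}
A \emph{barrier} at scale $n$ is a finite union of closed segments in $S(2n)$ which meets every path from $S(n)$ to the complement of $S(2n)$. Its \emph{width} is the length of its intersection with $\overline\cV$. Let $W(n)$ be the infimum of the widths of all barriers. Since $\partial S(n)$ is a barrier, $W(n)\le8n$.

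In Section~\ref{sec:barrier} we prove that there is $\kappa>0$ such that
\begin{equation}\label{eq:barrier}
\EE W(n)\lesssim n^{-\kappa}\theta(n),\qquad n\ge1.
\end{equation}

\subsection{Estimate on the exit time}

\begin{lemma}\label{lem:flux}
Let $\Sigma$ be a finite union of closed segments and points, of total length $\ell$. The initial conditions whose trajectories meet $\Sigma$ during $[0,t]$ have $m_\omega$-measure at most $\ell t$.
\end{lemma}

\begin{proof}
Divide $[0,t]$ into $k$ equal intervals. A trajectory which meets $\Sigma$ is within distance $t/(2k)$ of $\Sigma$ at the midpoint of one of them. The $t/(2k)$-neighbourhood of $\Sigma$ has area at most $\ell t/k+O(k^{-2})$. By invariance of $m_\omega$ and a union bound, the measure in question is at most $\ell t+O(1/k)$. Let $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:exit}
For $n\ge5$ and $t>0$,
\begin{equation}\label{eq:exit}
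\PP(\tau(n)\le t)\lesssim\theta(n)\min\big\{1,\ t\,n^{-2-\kappa}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
The particle stays in the closure of its void, so $\PP(\tau(n)<\infty)\le\theta(n/2)\lesssim\theta(n)$.

For the other bound, put $r=n/5$. A trajectory which starts in $S(r)$ and reaches distance $n$ from its starting point has left $S(2r)$, because $5>3\sqrt2$. It therefore meets every barrier at scale $r$, and it does so at a point of $\overline\cV$. Apply Lemma~\ref{lem:flux} to the intersection of a barrier with $\overline\cV$, and take the infimum over barriers:
\[
m_\omega\big\{(x,v):x\in S(r)\cap\cV,\ \tau(n)\le t\text{ for the trajectory from }(x,v)\big\}\le t\,W(r).
\]
By translation invariance, the left side has expectation $4r^2\,\PP(\tau(n)\le t)$. The claim follows from \eqref{eq:barrier} and \eqref{eq:quasi}.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:msd}]
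Let $n_t=t^{1/(2+\kappa)}$. By \eqref{eq:exit} and \eqref{eq:onearm},
\begin{align*}
\EE\Big[\sup_{s\le t}|X(s)|^2;\ \mathbf 0\in\cV\Big]
&=\int_0^\infty2n\,\PP(\tau(n)\le t)\,\mathrm dn\\
&\lesssim1+\int_0^{n_t}n^{1-\alpha}\,\mathrm dn+t\int_{n_t}^\infty n^{-1-\alpha-\kappa}\,\mathrm dn
\ \lesssim\ n_t^{2-\alpha}.
\end{align*}
It remains to divide by $\PP(\mathbf 0\in\cV)=e^{-\pi\lambda_c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quenched}]
The event $\{\tau(n)\le t\}$ belongs to $\mathcal F_n$. Thus \eqref{eq:conditioned} follows from \eqref{eq:domination} and \eqref{eq:exit}, and it also holds for $\PP_\infty$. Choose $\epsilon'\in(\epsilon,\kappa)$. Then
\[
\sum_{j\ge3}\PP_\infty\big(\tau(2^j)\le2^{j(2+\epsilon')}\big)\lesssim\sum_{j\ge3}2^{-j(\kappa-\epsilon')}<\infty.
\]
By the Borel--Cantelli lemma and the monotonicity of $\tau$, almost surely
$\tau(n)\ge(n/2)^{2+\epsilon'}\ge n^{2+\epsilon}$ for all large $n$.
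\end{proof}

\section{Derivation of the barrier estimate}\label{sec:barrier}

\subsection{Sketch of the proof of \eqref{eq:barrier}}
The width of a barrier is a passage time in a critical first-passage model, in which travel inside the discs is free. On the square lattice, M. Damron, W.-K. Lam and X. Wang \cite{DLW} bounded such passage times using invasion percolation and Kesten's scaling relations. Our argument needs only \eqref{eq:rsw}.

We grow the set $Z$ which can be reached from the bottom of a rectangle at cost at most $u$. The discs outside $Z$ are unexplored. Suppose that those connected to the top of the rectangle come close to $Z$ in $M$ places. Then raising $u$ by $\delta$ completes a crossing with probability at least of order $M\delta$. It therefore suffices to bound $\EE M$ from below, uniformly in the shape of $Z$. A reduction of this kind, to the worst possible explored set, appears in the proof of sharpness by H. Duminil-Copin and V. Tassion \cite{DT}.

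With positive probability, one of the $M$ places is also the end of a long vacant arm which avoids $Z$. By the Harris--FKG inequality, $\EE M$ is then at least of the order of the inverse probability of such an arm. The requirement that the arm avoid $Z$ gives the factor $n^{-\kappa}$.

\subsection{Arms which avoid a given set}
H. Kesten and Y. Zhang \cite{KZ} showed, for lattice percolation, that confining an arm to a sector costs a power of its length. We need a statement of this type which is uniform over all unbounded obstacles.

\begin{lemma}\label{lem:avoid}
There are constants $r_0\ge10$, $\kappa>0$ and $C$ with the following property. If $Z$ is a deterministic closed, unbounded, path-connected set which meets $B(r_0)$, then for all $R\ge r_0$,
\[
\PP\big(A(r_0,R)\text{ has a vacant crossing disjoint from }Z\big)\le CR^{-\kappa}\theta(R).
\]
\end{lemma}

\begin{proof}
Let $r_j=4^jr_0$. Let $E$ be the event that $A(r_0,R)$ has a vacant crossing, and $E_j$ the event that $A(r_0,r_j)$ has a vacant crossing disjoint from $Z$. The events $E_j$ decrease with $j$. We will show that
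\begin{equation}\label{eq:step}
\PP(E\cap E_j\cap E_{j+1}^c)\ge c\,\PP(E\cap E_j)\qquad\text{if }j\ge1\text{ and }8r_j\le R.
\end{equation}
Let $J$ be the largest such $j$; if there is none, the lemma is trivial. The event in the lemma is contained in $E\cap E_{J+1}$. By \eqref{eq:step}, its probability is at most $(1-c)^J\theta(r_0,R)$, and \eqref{eq:quasi} finishes the proof.

To prove \eqref{eq:step}, write $r=r_j$. The \emph{winding} of a crossing of $A(2r,3r)$ is the change of argument along it, from the inner circle to the outer one. The windings of two disjoint simple crossings differ by at most $2\pi$. Indeed, on the universal cover, a lift of one lies between two consecutive lifts of the other.

The set $Z$ contains a simple crossing $\Gamma$ of $A(2r,3r)$. By reflection symmetry, we may assume that its winding is at most $0$. Identify $\mathbb R^2$ with $\mathbb C$, and consider the two disjoint spirals
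\[
\sigma_1=\{se^{6\pi is}:3/2\le s\le7/2\},\qquad
\sigma_2=\{-se^{6\pi is}:1/4\le s\le9\}.
\]
Fix $\epsilon\in(0,1/4)$ so small that their $\epsilon$-neighbourhoods $U_1$ and $U_2$ are at positive distance, and that $\arg z-6\pi|z|$ is within $\pi/2$ of $2\pi\mathbb Z$ for all $z\in U_1$. Every crossing of $A(2r,3r)$ inside $rU_1$ then has winding at least $5\pi$.

Let $O$ be the event that $rU_1$ contains an occupied crossing of $A(2r,3r)$. On $O$, no crossing of this annulus can avoid both $\cO$ and $\Gamma$: a simple one would have winding at least $3\pi$ and at most $2\pi$. Hence $O\subset E_{j+1}^c$.

Let $V$ be the intersection of the following decreasing events:
\begin{enumerate}
\item $E_j$;
\item $A(4r,R)$ has a vacant crossing;
\item $A(r/2,r)$ and $A(4r,8r)$ each contain a vacant circuit around the origin;
\item $rU_2$ contains a vacant crossing of $A(r/2,8r)$.
\end{enumerate}
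These paths join up, so $V\subset E\cap E_j$. By RSW and the Harris--FKG inequality,
\[
\PP(O)\ge c,\qquad\PP(V)\ge c\,\PP(E_j)\,\theta(4r,R).
\]
If $r_0$ is large enough, $rU_1$ is at distance greater than $2$ from all the sets involved in $V$. Then $O$ and $V$ are independent, and
\[
\PP(E\cap E_j\cap E_{j+1}^c)\ge\PP(O)\PP(V)\ge c\,\PP(E_j)\,\theta(4r,R).
\]
On the other hand, $\PP(E\cap E_j)\le\PP(E_j)\,\theta(4r,R)$, again by independence. This proves \eqref{eq:step}.
\end{proof}

\subsection{Contacts with an explored set}
Fix $\kappa$ as in Lemma~\ref{lem:avoid}. For the rest of the section $n$ is large, and
\[
\beta=n^{-\kappa}\theta(n),\qquad\mathcal R=[0,n]\times[0,5n].
\]
Call a set $Z$ \emph{admissible} if it is path-connected, is contained in $\{h\le4n+3\}$, and is the union of a half-plane $\{h\le h_0\}$, $h_0\ge1$, with finitely many closed discs of radius at least $1$.

A point $b\in\omega$ is \emph{linked to the top in} a set $U$ if there are points $b=b_0,\dots,b_k$ of $\omega\cap U$ with $|b_i-b_{i-1}|\le2$ for all $i$ and $h(b_k)\ge4n$. Define the layer
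\[
L_\delta=\{x\in\mathcal R:0<\dist(x,Z)\le\delta\},
\]
and let $g_\delta(Z)$ be the probability that some point of $\omega\cap L_\delta$ is linked to the top in $\mathcal R\setminus Z$.

\begin{lemma}\label{lem:contact}
There is $c_1>0$ such that, for all large $n$ and all admissible $Z$,
\[
\liminf_{\delta\downarrow0}\frac{g_\delta(Z)}{\delta}\ge\frac{c_1}{\beta}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal R'=[n/4,3n/4]\times[0,9n/2]$. Tile the plane by squares of side $1/3$. Let $\mathcal Q$ be the finite set of squares containing a point of $\mathcal R'$ at distance exactly $2$ from $Z$, and choose such a point $x_Q$ in each $Q\in\mathcal Q$. Define two events:
\begin{itemize}
\item[$O_Q$:] some point of $\omega\cap B(x_Q,3/2)$ is linked to the top in $\{x\in\mathcal R:\dist(x,Z)\ge1\}$;
\item[$V_Q$:] the annulus $x_Q+A(r_0,n/4)$ has a vacant crossing disjoint from $Z$.
\end{itemize}
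Here $Z$ is deterministic and $\omega$ is an unconditioned Poisson process on the whole plane. We first show that
\begin{equation}\label{eq:manycontacts}
\sum_{Q\in\mathcal Q}\PP(O_Q)\ge\frac c\beta.
\end{equation}

By RSW and independence, with probability at least $c$ the left third of $\mathcal R'$ has an occupied top-bottom crossing and the right third has a vacant one. On this event, every left-right crossing of $\mathcal R'$ meets $\partial\cO$. Hence $\partial\cO\cap\mathcal R'$, which is a finite union of arcs, contains a curve from the top of $\mathcal R'$ to its bottom. The top is at distance at least $n/2-3$ from $Z$, and the bottom lies in $Z$. Follow the curve from the top until it first comes to distance $2$ from $Z$. Call this initial piece $\gamma$, and let $Q\in\mathcal Q$ contain its last point.

The curve $\gamma$ consists of arcs of unit circles centred at points of $\omega$. These centres lie in $\mathcal R$, at distance at least $1$ from $Z$, and consecutive ones are at most $2$ apart. The first has height at least $4n$, and the last is within $3/2$ of $x_Q$. Thus $O_Q$ occurs. There is also a vacant path running alongside $\gamma$, within distance $1$ of it. This path avoids $Z$ and crosses $x_Q+A(r_0,n/4)$, so $V_Q$ occurs.

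The event $O_Q$ is increasing and $V_Q$ is decreasing. By the Harris--FKG inequality, Lemma~\ref{lem:avoid} and \eqref{eq:quasi},
\[
c\le\sum_{Q\in\mathcal Q}\PP(O_Q\cap V_Q)\le\sum_{Q\in\mathcal Q}\PP(O_Q)\PP(V_Q)\lesssim\beta\sum_{Q\in\mathcal Q}\PP(O_Q).
\]
This is \eqref{eq:manycontacts}.

We now extend these connections into $L_\delta$, for $\delta<1/5$. Fix $Q\in\mathcal Q$. Let $p$ be a point of $Z$ nearest to $x_Q$, and let $e=(x_Q-p)/2$, a unit vector. The interior of $B(x_Q,2)$ misses $Z$. A disc or half-plane of $Z$ containing $p$ is therefore tangent to $B(x_Q,2)$ at $p$, and so contains $B(p-e,1)$. Consider the square
\[
K_Q=\{p+se+s'e^\perp:|s|,|s'|\le1/4\}.
\]
Each segment across $K_Q$ in the direction $e$ starts in $Z$ and ends at distance at least $1/5$ from $Z$. Since $\dist(\cdot,Z)$ is $1$-Lipschitz, the segment has length at least $\delta$ in $L_\delta$. Consequently,
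\begin{equation}\label{eq:layer}
|K_Q\cap L_\delta|\ge\delta/2.
\end{equation}

Call $Q$ a \emph{contact} if $O_Q$ occurs and both $B(x_Q,1/2)$ and $B(p+e,1/2)$ contain a point of $\omega$. These two discs lie in $\mathcal R$, at distance at least $1/2$ from $Z$. In the list
\[
B(x_Q,3/2),\quad B(x_Q,1/2),\quad B(p+e,1/2),\quad K_Q,
\]
points of consecutive sets are at most $2$ apart. So if $Q$ is a contact, every point of $\omega\cap K_Q\cap L_\delta$ is linked to the top in $\mathcal R\setminus Z$.

Let $M$ be the number of contacts. By the Harris--FKG inequality and \eqref{eq:manycontacts}, $\EE M\ge c/\beta$. The set of contacts does not depend on $\delta$ and is independent of $\omega\cap L_\delta$. Since $K_Q\subset B(x_Q,3)$, each point of the plane lies in a bounded number of the squares $K_Q$. By \eqref{eq:layer}, the union of $K_Q\cap L_\delta$ over all contacts has area at least $cM\delta$. Thus
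\[
g_\delta(Z)\ge\EE\big[1-e^{-cM\delta}\big].
\]
As $M\le\sharp\mathcal Q$, we may divide by $\delta$ and let $\delta\downarrow0$ to obtain the lemma.
\end{proof}

\subsection{Proof of \eqref{eq:barrier}}
A \emph{chain} is a sequence $a_0,\dots,a_k$ of points of $\omega\cap\mathcal R$. Its \emph{cost} is
\[
(h(a_0)-1)_++\sum_{i=1}^k(|a_i-a_{i-1}|-2)_+.
\]
Join $a_0$ vertically to the bottom of $\mathcal R$, and join consecutive points by segments. The result is a polygonal path in $\mathcal R$ whose length in $\overline\cV$ is at most the cost. Let $d(a)$ be the least cost of a chain ending at $a$, and set
\[
T=\min\{d(a):a\in\omega\cap\mathcal R,\ h(a)\ge4n\},
\]
with $\min\emptyset=\infty$.

\begin{lemma}\label{lem:tail}
For all large $n$ and all $u\in[0,1]$,
\[
\PP(T>u)\le\exp(-c_1u/\beta).
\]
\end{lemma}

\begin{proof}
Fix $u\in[0,1)$ and define
\[
\mathcal C=\{a\in\omega\cap\mathcal R:d(a)\le u\},\qquad
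Z=\{h\le1+u\}\cup\bigcup_{a\in\mathcal C}B\big(a,\,2+u-d(a)\big).
\]
By the definition of the cost, for $b\in\omega\cap\mathcal R$ and $\delta\ge0$,
\begin{equation}\label{eq:grow}
\dist(b,Z)\le\delta\quad\Longrightarrow\quad d(b)\le u+\delta.
\end{equation}
In a chain of cost at most $u$, all points belong to $\mathcal C$. The first lies in the half-plane $\{h\le1+u\}$, and each later one lies in the disc of $Z$ centred at its predecessor. Hence $Z$ is path-connected. On $\{T>u\}$, all points of $\mathcal C$ have height less than $4n$, and $Z$ is admissible.

We claim that, given $\mathcal C$, the other points of $\omega\cap\mathcal R$ form a Poisson process of intensity $\lambda_c$ on $\mathcal R\setminus Z$. Call a finite set $D\subset\mathcal R$ \emph{reachable} if each of its points is the end of a chain in $D$ of cost at most $u$. Let $Z(D)$ be defined like $Z$, using only chains in $D$. For $D\subset\omega\cap\mathcal R$, we have $\mathcal C=D$ if and only if $D$ is reachable and $(\omega\cap\mathcal R)\setminus D$ misses $Z(D)$; in that case $Z=Z(D)$. Necessity follows from \eqref{eq:grow}. For sufficiency, note that the first point outside $D$ on a chain of cost at most $u$ would lie in $Z(D)$. The multivariate Mecke formula \cite[Theorem~4.4]{LP} now gives, for nonnegative measurable $f_1$ and $f_2$,
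\begin{multline*}
\EE\big[f_1(\mathcal C)\,f_2((\omega\cap\mathcal R)\setminus\mathcal C)\big]\\
=\sum_{k\ge0}\frac{\lambda_c^k}{k!}\int_{\mathcal R^k}\mathbf 1[D\text{ is reachable}]\,f_1(D)\,
e^{-\lambda_c|\mathcal R\cap Z(D)|}\;\EE f_2\big(\omega\cap(\mathcal R\setminus Z(D))\big)\,\mathrm dD.
\end{multline*}
This proves the claim.

Suppose that a point of $\omega\cap L_\delta$ is linked to the top in $\mathcal R\setminus Z$. Steps of length at most $2$ cost nothing, so \eqref{eq:grow} gives $T\le u+\delta$. The event $\{T>u\}$ is determined by $\mathcal C$. Writing $F(u)=\PP(T>u)$, we obtain
\[
F(u)-F(u+\delta)\ge\EE\big[g_\delta(Z);\ T>u\big].
\]
By Fatou's lemma and Lemma~\ref{lem:contact},
\[
\liminf_{\delta\downarrow0}\frac{F(u)-F(u+\delta)}{\delta}\ge\frac{c_1}{\beta}F(u).
\]
On any interval $[0,u]\subset[0,1]$ where $F$ is positive, $-\log F$ is therefore a nonnegative, nondecreasing function whose derivative is almost everywhere at least $c_1/\beta$. It follows that $-\log F(u)\ge c_1u/\beta$.
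\end{proof}

We can now conclude. Stopping the path of an optimal chain when it first reaches height $4n$ gives a crossing of $[0,n]\times[0,4n]$ in the long direction, with length at most $T$ in $\overline\cV$. The region between $\partial S(n)$ and $\partial S(2n)$ is the union of four congruent copies of this rectangle, and long crossings of all four form a barrier. The law of $\omega$ is invariant under isometries, so
\[
W(n)\le\min\{8n,\ T_1+T_2+T_3+T_4\},
\]
where each $T_i$ has the law of $T$. By Lemma~\ref{lem:tail},
\[
\EE W(n)\le4\,\EE\min\{T,1\}+32n\,\PP(T>1)\le\frac{4\beta}{c_1}+32n\,e^{-c_1/\beta}\lesssim\beta.
\]
The last step uses $n\le\beta^{-1/\kappa}$. This proves \eqref{eq:barrier} for large $n$. For bounded $n$, it follows from $W(n)\le8n$.

\appendix
\section{Subdiffusivity of other equilibrium motions}

We make Remark~\ref{rem:general} precise. For each configuration $\omega$, let $\mu_\omega$ be a measure on locally absolutely continuous paths $X:[0,\infty)\to\overline\cV$. Assume that $\mu_\omega$ is measurable in $\omega$ and covariant under translations. Assume also that there is a constant $K$ such that, for all Borel sets $U$ and all $t>0$,
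\begin{equation}\label{eq:equilibrium}
\mu_\omega(X(0)\in U)\le K|U|,\qquad
\int\!\!\int_0^t\mathbf 1_U(X(s))\,|X'(s)|\,\mathrm ds\,\mathrm d\mu_\omega\le Kt|U|.
\end{equation}

These conditions hold for the billiard in a constant magnetic field, which has unit speed and preserves $m_\omega$. They also hold for the intensity measure of the trajectories of a gas with a nonnegative pair potential, in a translation-covariant grand canonical Gibbs state, whenever its dynamics exists and preserves that state. In that case the density is bounded by the activity, and the velocities are Maxwellian and independent of the positions.

\begin{theorem}
Under \eqref{eq:equilibrium}, for all $t\ge1$,
\[
\EE\int\mathbf 1\big[X(0)\in[0,1]^2\big]\,\sup_{s\le t}|X(s)-X(0)|^2\,\mathrm d\mu_\omega\lesssim K\,t^{\frac{2-\alpha}{2+\kappa}}.
\]
\end{theorem}

\begin{proof}
Let $n\ge5$ and $r=n/5$. Let $\Sigma$ be the intersection of $\overline\cV$ with a barrier at scale $r$ of width $\ell$. A path which starts in $S(r)$ and has $\tau(n)\le t$ meets $\Sigma$, and reaches distance at least $r/2$ from $\Sigma$, by time $t$. For $\epsilon<r/2$, it therefore has length at least $\epsilon$ in the $\epsilon$-neighbourhood of $\Sigma$. That neighbourhood has area at most $2\ell\epsilon+O(\epsilon^2)$. By \eqref{eq:equilibrium} and Markov's inequality, letting $\epsilon\downarrow0$, such paths have $\mu_\omega$-measure at most $2K\ell t$.

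Take the infimum over barriers, and use translation covariance and \eqref{eq:barrier}. This gives the second of the two bounds
\[
\EE\,\mu_\omega\big(X(0)\in[0,1]^2,\ \tau(n)\le t\big)\lesssim K\theta(n)\min\big\{1,\ t\,n^{-2-\kappa}\big\}.
\]
The first follows from the first condition in \eqref{eq:equilibrium}, since a path stays in the closure of its void. Integrating in $n$, as in the proof of Theorem~\ref{thm:msd}, completes the proof.
\end{proof}

\end{document}
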